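\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mat}{\R^{d\times d}}
\newcommand{\Sym}{\R^{d\times d}_{\mathrm{sym}}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Lrm}{\mathrm{L}}
\newcommand{\Wrm}{\mathrm{W}}
\newcommand{\Crm}{\mathrm{C}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
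\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\infc}{\mathbin{\square}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}

\title[Limits of integral functionals in BD]{Limits of non-convex integral functionals in the space of functions of bounded deformation, and linearization of finite elasticity at linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\Gamma$-limits of functionals $\int_\Omega f_j(\nabla u)\dd x$ whose integrands converge locally uniformly to a function $f$ of the symmetrized gradient and whose relaxed growth becomes linear in the limit. The $f_j$ need not be convex, they may be geometrically nonlinear, and at large strains they are restricted only by invariance and growth bounds. Every limit is a functional on $\BD(\Omega)$ with density
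\[
  \SQ(f\infc h_K),
\]
the symmetric-quasiconvex envelope of the infimal convolution of $f$ with the support function of a convex set $K$ of stresses, and $K$ is determined by the limiting cost of pure jumps. Thus concentrations always act as perfect plasticity, even in the presence of oscillations. As an application we find the small-strain limit of frame-indifferent energies in the endpoint case $p=1$. In contrast to the case $p>1$, it can differ from the relaxation of the formal linearization, and it does so for $\dist(F,\SO(d))$. The proof rests on a stopping-time construction which replaces arbitrary concentrations by concentrations along symmetric tensor products without increasing the energy.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded Lipschitz domain. The natural space for small-strain energies with linear growth is $\BD(\Omega)$, whose elements are the maps $u\in\Lrm^1(\Omega;\R^d)$ for which the symmetrized derivative $Eu=\Ecal u\,\Lcal^d+E^su$ is a finite measure~\cite{TS80,ACD97}. For a \emph{fixed} integrand the theory is by now well developed. Rindler~\cite{Rin11} proved weak* lower semicontinuity for symmetric-quasiconvex integrands. De~Philippis and Rindler~\cite{DR16} showed that the polar of $E^su$ lies in the cone
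\[
  \Lambda:=\{a\odot b : a,b\in\R^d\},\qquad a\odot b:=\tfrac12(a\otimes b+b\otimes a),
\]
and the relaxation was identified in~\cite{ADR20}.

Functionals on $\BD(\Omega)$, however, usually arise as \emph{limits} of other models, in which the integrand varies. Under $p$-growth with $p>1$ this causes no surprises. Concentrations can be removed by the decomposition lemma~\cite{FMP98}, and the $\Gamma$-limit is the relaxation of the pointwise limit. This remains so when finite elasticity is linearized~\cite{DNP02,Sch08,ADD12,JS14}. For $p=1$ the decomposition lemma, Korn's inequality and the geometric rigidity estimate all fail (see~\cite{CFM05} for the last two). A finite amount of energy can then sit at strains which escape to infinity, where the pointwise limit carries no information.

In this work we show that everything which happens at those strains is recorded by a single convex set. To treat geometrically linear and nonlinear energies together, let $\eps_j\in[0,1]$ with $\eps_j\to0$, and measure the strain of $A\in\Mat$ by
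\[
  s_j(A):=\eps_j^{-1}\dist(I+\eps_jA,\SO(d))\quad\text{if $\eps_j>0$,}\qquad
  s_j(A):=|\sym A|\quad\text{if $\eps_j=0$.}
\]
We call a sequence of continuous functions $f_j\colon\Mat\to[0,\infty)$ \textbf{admissible} if the following two conditions hold.
\begin{itemize}
\item[(A1)] \emph{Frame-indifference.} If $\eps_j>0$, then $f_j(A)=f_j(B)$ whenever $I+\eps_jB\in\SO(d)(I+\eps_jA)$. If $\eps_j=0$, then $f_j(A)=f_j(\sym A)$.
\item[(A2)] \emph{Growth.} There are $L\geq2$, numbers $1\leq R_j\to\infty$, and convex functions $\Theta_j\colon[0,\infty)\to[0,\infty)$ with $\Theta_j(t)=t$ for $t\leq R_j$ and $\Theta_j(2t)\leq L\Theta_j(t)$ for all $t$, such that
\[
  f_j\geq L^{-1}\Theta_j(s_j)-L,\qquad \Q f_j\leq L\bigl(1+\Theta_j(s_j)\bigr).
\]
\end{itemize}
Here $\Q$ denotes the quasiconvex envelope. Since the upper bound concerns only $\Q f_j$, the pointwise limit of the $f_j$ may grow arbitrarily fast. We write $\SQ$ for the symmetric-quasiconvex envelope, $h_K(B):=\max_{\sigma\in K}\sigma:B$, and
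\[
  (f\infc h_K)(A):=\inf_{B\in\Sym}\bigl[f(A-B)+h_K(B)\bigr].
\]

\begin{theorem}\label{thm:main}
Let $(f_j)$ be admissible and let $f_j\to f$ locally uniformly on $\Sym$. Pass to a subsequence along which $\Q f_j$ converges locally uniformly, which is always possible. Then
\begin{equation}\label{eq:K}
  K:=\Bigl\{\sigma\in\Sym : a\cdot\sigma b\leq\lim_{t\to\infty}\lim_{j\to\infty}\frac{\Q f_j(t\,a\otimes b)}{t}\ \text{ for all $a,b\in\R^d$}\Bigr\}
\end{equation}
is a compact convex neighborhood of the origin, and
\begin{equation}\label{eq:formula}
  \lim_{j\to\infty}\Q f_j(A)=\bar f(\sym A),\qquad \bar f:=\SQ(f\infc h_K).
\end{equation}
Let $\Fcal_j(u):=\int_\Omega f_j(\nabla u)\dd x$ for Lipschitz $u$, and $\Fcal_j(u):=+\infty$ otherwise.
\begin{itemize}
\item[(i)] The $\Fcal_j$ $\Gamma$-converge in $\Lrm^1(\Omega;\R^d)$ to the functional which is $+\infty$ outside $\BD(\Omega)$ and is given on $\BD(\Omega)$ by
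\[
  \Fcal(u):=\int_\Omega\bar f(\Ecal u)\dd x+\int_\Omega h_K\Bigl(\frac{\mathrm{d}E^su}{\mathrm{d}|E^su|}\Bigr)\dd|E^su|.
\]
\item[(ii)] If the $\Fcal_j$ are restricted to maps that agree on $\partial\Omega$ with a given $u_0\in\Crm^\infty(\R^d;\R^d)$, then sequences of bounded energy are bounded in $\BD(\Omega)$, and the $\Gamma$-limit is
\[
  \Fcal(u)+\int_{\partial\Omega}h_K\bigl((u-u_0)\odot n_\Omega\bigr)\dd\Hcal^{d-1},
\]
where $n_\Omega$ is the inner unit normal.
\end{itemize}
\end{theorem}

The heart of the theorem is~\eqref{eq:formula}. It says that the limit describes an elastic--perfectly plastic material with elastic energy $f$ and yield set $K$. Although no convexity is assumed, the plastic dissipation $h_K$ is always convex. Moreover, the yield condition always has the form familiar from the criteria of Tresca and Mohr: it constrains only the tractions $\sigma b$. Every $f$, and every set $K$ of this form, can be prescribed (Remark~\ref{rem:converse}).

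Our main application is the endpoint case of the linearization problem. For a frame-indifferent energy $W$ that is comparable to $\dist(F,\SO(d))$ near $\SO(d)$, Corollary~\ref{cor:lin} gives the $\Gamma$-limit of $\eps^{-1}\int W(I+\eps\nabla u)\dd x$. The yield set is
\[
  K=\{\sigma : a\cdot\sigma b\leq\Q W(I+a\otimes b)\text{ for all $a,b$}\},
\]
so the small-strain theory depends on the values of $W$ at \emph{finite} strains. We give a necessary and sufficient condition for the formal linearization to be correct, and show that it is violated by $W=\dist(\cdot,\SO(d))$.

Three earlier results are closely related. Babadjian, Iurlano and Rindler~\cite{BIR21} found a convex density of the form $f\infc h_K$ as the limit of a model of brittle damage, for isotropic quadratic phases in dimensions two and three. Their lower bound uses quadratic null Lagrangians. Kristensen and Rai\c{t}\u{a}~\cite{KR21} studied the concentration part of gradient Young measures by means of the \emph{convex deficiency} of an integrand, which is the role played here by $h_K$. Recently, Gennaioli and Rindler~\cite{GR26} proved the $\Lrm^1$-version of Bouchitt\'e's Vanishing Mass Conjecture: if a sequence satisfies a first-order linear constraint and tends to zero in measure, then its distribution of directions is a superposition of measures with barycenters in the wave cone. Formula~\eqref{eq:formula} is a variational counterpart of that principle, but it requires information of a different kind. Our sequences oscillate as well as concentrate. The energy of a concentration is not a function of its distribution of directions, since it depends on the amplitude and on the rotation. Finally, as $f$ is not convex, we have to modify the concentrations within the class of symmetrized gradients while keeping the oscillations intact.

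The strategy is as follows. Given an almost optimal map for $\Q f_j(A)$, we consider the Whitney decompositions of many widely separated superlevel sets of the maximal function of its energy density. A telescoping sum shows that between some two consecutive levels almost no strain is lost and almost none cancels. In a typical cube of the lower level, the averages of the strain over the cubes of the upper level therefore all point in one direction, and they occupy a vanishing fraction of the volume. A Fourier multiplier argument in the spirit of~\cite{DR16} forces this direction to lie in $\Lambda$. In such directions the energy is bounded below by $h_K$, whatever the microstructure, and we may replace the map inside the cube by a smoother one whose $h_K$-energy is no larger. Outside the superlevel set the map is left unchanged, and there $f_j$ is close to $f$. For $\eps_j>0$ we also need a substitute for geometric rigidity in $\Lrm^1$. The gradient cannot be estimated, but the $\BD$-norm can.

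Section~\ref{sc:setup} collects notation and auxiliary facts, and Section~\ref{sc:rigidity} contains the rigidity and compactness results. A lower bound in terms of $\lim\Q f_j$ is proved by blow-up in Section~\ref{sc:blowup}. Section~\ref{sc:replacement} carries out the replacement of concentrations and proves~\eqref{eq:formula}. In Section~\ref{sc:gamma} we complete the proof of Theorem~\ref{thm:main} and give the applications. Section~\ref{sc:remarks} lists what remains open.

\section{Setup and auxiliary results}\label{sc:setup}

\subsection{Notation and functions of bounded deformation}

Matrices carry the Frobenius norm, $Y:=(0,1)^d$, and $\varrho(F):=\dist(F,\SO(d))$. Domains are connected, and $(\eta_r)_{r>0}$ is a family of standard mollifiers. Constants $C,c>0$ may change from line to line, but never depend on $j$. For a positively $1$-homogeneous function $h$ and a measure $\mu$ we write $h(\mu):=h(\mathrm{d}\mu/\mathrm{d}|\mu|)\,|\mu|$.

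A \textbf{rigid deformation} is an affine map with skew-symmetric gradient. On a bounded Lipschitz domain $U$, the space $\BD(U)$ embeds continuously into $\Lrm^{d/(d-1)}$ and compactly into $\Lrm^1$, and its elements have $\Lrm^1$-traces~\cite{TS80}. In particular $\int_U\nabla w\dd x$, being a boundary integral, is continuous in the $\BD$-norm. The Poincar\'e inequality modulo rigid deformations therefore gives, for Lipschitz $w$,
\begin{equation}\label{eq:poincare}
  \|w\|_{\Lrm^1(U)}\leq C\|\Ecal w\|_{\Lrm^1(U)}\qquad\text{if $\textstyle\int_Uw=0$ and $\textstyle\int_U\nabla w$ is symmetric.}
\end{equation}

\subsection{Quasiconvexity}\label{ssc:qc}

For continuous $p\colon\Mat\to[0,\infty)$, the largest quasiconvex function below $p$ is
\[
  \Q p(A)=\inf\Bigl\{\int_Yp(A+\nabla\varphi)\dd x : \varphi\in\Wrm^{1,\infty}_0(Y;\R^d)\Bigr\}.
\]
We identify a function $p$ on $\Sym$ with $p\circ\sym$. Then $\SQ p=\Q p$.

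The following facts are standard, see~\cite{Dac08}. Quasiconvexity may be tested with Lipschitz maps that are periodic with respect to any lattice. Quasiconvex functions are convex along rank-one lines, so their Lipschitz constant on a ball $B(0,r)$ is at most $C/r$ times their oscillation on $B(0,2r)$. If $u\in\Crm^\infty(\overline\Omega;\R^d)$ and $\delta>0$, there is $v\in u+\Wrm_0^{1,\infty}(\Omega;\R^d)$ with
\begin{equation}\label{eq:relax}
  \|v-u\|_\infty\leq\delta,\qquad\int_\Omega p(\nabla v)\dd x\leq\int_\Omega\Q p(\nabla u)\dd x+\delta.
\end{equation}
This needs no growth condition: one adds rescaled test functions on finitely many small disjoint cubes that cover most of $\Omega$.

The next lemma is the observation behind the convex deficiency of~\cite{KR21}.

\begin{lemma}\label{lem:deficiency}
Let $\gamma\colon\Lambda\to[0,\infty)$ be positively $1$-homogeneous, and put $K:=\{\sigma\in\Sym : \sigma:P\leq\gamma(P)\text{ for all }P\in\Lambda\}$. Then $K$ is compact and convex. If $p\geq0$ is symmetric-quasiconvex with linear growth and $\lim_{t\to\infty}p(tP)/t\leq\gamma(P)$ for all $P\in\Lambda$, then
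\[
  p(A+B)\leq p(A)+h_K(B)\qquad\text{for all $A,B\in\Sym$.}
\]
\end{lemma}

\begin{proof}
The function $h(B):=\inf\{\sum_i\gamma(P_i) : P_i\in\Lambda,\ \sum_iP_i=B\}$ is finite and sublinear, and its subdifferential at the origin is $K$. Hence $K$ is compact and convex, and $h=h_K$. The function $p$ is Lipschitz, so for $P\in\Lambda$ the convex function $t\mapsto p(A+tP)$ has slope at most $\gamma(P)$ at $+\infty$. Thus $p(A+P)\leq p(A)+\gamma(P)$. Now iterate.
\end{proof}

\subsection{Gauges}\label{ssc:gauges}

From now on $(f_j)$ is admissible. Let $\Theta\colon[0,\infty)\to[0,\infty)$ be convex with $\Theta(0)=0$ and $\Theta(2t)\leq L\Theta(t)$. With $q_0:=\log_2L$ we have
\begin{equation}\label{eq:doubling}
  \Theta(\lambda t)\leq\lambda\Theta(t)\quad(0\leq\lambda\leq1),\qquad
  \Theta(\lambda t)\leq L\lambda^{q_0}\Theta(t)\quad(\lambda\geq1),
\end{equation}
and $\Theta(s+t)\leq L(\Theta(s)+\Theta(t))$. If $\Psi$ is doubling and $\Psi(t)/t$ is non-decreasing, then $\Psi$ is comparable to the convex function $\int_0^t\Psi(s)s^{-1}\dd s$. Such a $\Psi$ therefore satisfies Jensen's inequality up to a constant. We use these facts without further comment.

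Set $\Phi(t):=\min\{t^{3/2},t\}$. By Taylor expansion for small $B$, and trivially for large $B$,
\begin{equation}\label{eq:taylor}
  \bigl|\varrho(I+B)-|\sym B|\bigr|\leq C\min\{|B|^2,|B|\}\leq C\Phi(|B|).
\end{equation}
Define
\[
  \omega_j(A):=\eps_j^{-1}\Phi(\eps_j|A|),\qquad n_j(A):=\Theta_j\bigl(|\sym A|+\omega_j(A)\bigr),
\]
with $\omega_j:=0$ if $\eps_j=0$. Then $n_j(A)\geq|\sym A|+\omega_j(A)$, and $n_j(A)\to|\sym A|$ locally uniformly. Moreover,
\begin{equation}\label{eq:n}
  \Theta_j(s_j(A))\leq Cn_j(A)\leq C\Theta_j(|A|),\qquad n_j(A+B)\leq C\bigl(n_j(A)+n_j(B)\bigr).
\end{equation}
The exponent $3/2$ is chosen below $2$ for the sake of the following lemma.

\begin{lemma}\label{lem:rotations}
Let $M>0$. For large $j$, every $B\in\Mat$ with $\omega_j(B)\leq M$ satisfies $\eps_j|B|^2\leq M^{4/3}\eps_j^{1/3}$, and there is $S\in\Sym$ with
\[
  |S-\sym B|\leq C\eps_j|B|^2,\qquad f_j(B)=f_j(S),\qquad\Q f_j(B)=\Q f_j(S).
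\]
In particular, if $f_j\to f$ locally uniformly on $\Sym$, then
\begin{equation}\label{eq:uniform}
  \sup\bigl\{|f_j(B)-f(\sym B)| : n_j(B)\leq M\bigr\}\to0.
\end{equation}
\end{lemma}

\begin{proof}
The envelope $\Q f_j$ inherits (A1), as one sees by rotating the values of the test functions. If $\eps_j=0$, take $S=\sym B$. If $0<\eps_j<1/M$, then $\omega_j(B)\leq M$ forces $\eps_j|B|<1$, and hence $\eps_j^{1/2}|B|^{3/2}\leq M$. This is the first claim, and it shows that $\eps_j|B|$ is small. Define $S$ by the polar decomposition $I+\eps_jB=R(I+\eps_jS)$.
\end{proof}

\section{Rigidity and compactness}\label{sc:rigidity}

Throughout this section $U\subset\R^d$ is a bounded Lipschitz domain.

\subsection{Geometric rigidity in the $\BD$-norm}

We use two published results.
\begin{itemize}
\item \emph{Truncation} \cite[Proposition~A.1]{FJM02}. For $y\in\Wrm^{1,1}(U;\R^d)$ and $\lambda>0$ there is a Lipschitz map $\bar y$ with $|\nabla\bar y|\leq C\lambda$ and $|\{y\neq\bar y\}|\leq C\lambda^{-1}\int_{\{|\nabla y|>\lambda\}}|\nabla y|\dd x$.
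\item \emph{Rigidity with mixed growth} \cite[Theorem~1.1]{CDM14}. Let $1<p_1<p_2<\infty$ and $\varrho(\nabla y)=k_1+k_2$ with $k_i\in\Lrm^{p_i}(U)$. Then $\nabla y=R+F_1+F_2$ with $R\in\SO(d)$ and $\|F_i\|_{\Lrm^{p_i}}\leq C\|k_i\|_{\Lrm^{p_i}}$.
\end{itemize}
Combining truncation with rigidity is a familiar device~\cite{FJM02,ADD12}. An $\Lrm^1$-estimate of the displacement by a different nonlinear strain was given by Kohn~\cite{Koh82}.

\begin{proposition}\label{prop:rigidity}
Let $y\colon U\to\R^d$ be Lipschitz, let $\bar F$ be the mean of $\nabla y$, and let $R$ be a rotation closest to $\bar F$. Then $R^T\bar F$ is symmetric, and for every $\Theta$ as in Section~\ref{ssc:gauges},
\begin{equation}\label{eq:rigidity}
  \int_U\Theta\bigl(|\sym(R^T\nabla y)-I|+\Phi(|\nabla y-R|)\bigr)\dd x\leq C(U,L)\int_U\Theta(\varrho(\nabla y))\dd x.
\end{equation}
In particular, for some $y_0\in\R^d$,
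\begin{equation}\label{eq:BDrigidity}
  \varrho(\bar F)+\|R^T(y-y_0)-\mathrm{id}\|_{\BD(U)}\leq C(U)\int_U\varrho(\nabla y)\dd x.
\end{equation}
\end{proposition}

\begin{proof}
The symmetry of $R^T\bar F$ is the optimality condition for $R$. Write $J:=\int_U\Theta(\varrho(\nabla y))\dd x$.

\emph{Step 1.} Truncate at the level $\lambda=2\sqrt d$. Where $|\nabla y|>\lambda$ we have $\varrho(\nabla y)\geq|\nabla y|/2\geq1$, so $\Theta(1)\,|\{y\neq\bar y\}|\leq CJ$. Since $|\nabla y-\nabla\bar y|\leq C+\varrho(\nabla y)$, it follows that
\begin{equation}\label{eq:trunc}
  \int_U\Theta(|\nabla y-\nabla\bar y|)\dd x\leq CJ.
\end{equation}
Put $\Psi_0(t):=\Theta(t^{3/2})$. As $\nabla\bar y$ is bounded, we obtain
\[
  \int_U\Psi_0(\varrho(\nabla\bar y))\dd x\leq C\int_U\Theta(\varrho(\nabla\bar y))\dd x\leq CJ.
\]

\emph{Step 2.} Let $p_1:=5/4$, $p_2:=3q_0/2+1$ and $\phi(t):=\min\{t^{p_1},t^{p_2}\}$. For $s>0$, apply rigidity with mixed growth to $\bar y$, taking for $k_1$ and $k_2$ the parts of $\varrho(\nabla\bar y)$ on the sets where it is larger than $s$ and at most $s$. This gives a rotation $R_s$ with
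\[
  \int_U\phi\bigl(|\nabla\bar y-R_s|/s\bigr)\dd x\leq C\int_U\phi\bigl(\varrho(\nabla\bar y)/s\bigr)\dd x.
\]
By Jensen's inequality, $R_s$ may be replaced by the mean $G$ of $\nabla\bar y$, which does not depend on $s$. By~\eqref{eq:doubling}, the integral $\int_0^\infty\phi(t/s)\Psi_0(s)s^{-1}\dd s$ is comparable to $\Psi_0(t)$. Integrating in $s$ we therefore get $\int_U\Psi_0(|\nabla\bar y-G|)\dd x\leq CJ$.

\emph{Step 3.} The function $\Psi:=\Theta\circ\Phi$ is at most $\min\{\Psi_0,\Theta\}$. Step~2 and~\eqref{eq:trunc} give $\int_U\Psi(|\nabla y-G|)\dd x\leq CJ$. By Jensen's inequality we may replace $G$ by $\bar F$. We may then replace $\bar F$ by $R$, because $|\bar F-R|=\varrho(\bar F)\leq\varrho(\nabla y)+|\nabla y-\bar F|$. Together with~\eqref{eq:taylor} for $B=R^T\nabla y-I$, this proves~\eqref{eq:rigidity}.

For~\eqref{eq:BDrigidity}, take $\Theta(t)=t$, use~\eqref{eq:poincare}, and note that $R^T\bar F-I$ is the mean of $\sym(R^T\nabla y)-I$.
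\end{proof}

\subsection{Sequences of bounded energy}

\begin{lemma}\label{lem:compact}
Let $u_j\colon U\to\R^d$ be Lipschitz maps with $\sup_j\int_Uf_j(\nabla u_j)\dd x<\infty$. Suppose that $(u_j)$ is bounded in $\Lrm^1$ on some ball $U'\subset U$. Then
\[
  \sup_j\Bigl(\|u_j\|_{\BD(U)}+\int_Un_j(\nabla u_j)\dd x\Bigr)<\infty.
\]
\end{lemma}

\begin{proof}
If $\eps_j=0$, this follows from (A2) and~\eqref{eq:poincare}. Otherwise apply Proposition~\ref{prop:rigidity} to $y=\mathrm{id}+\eps_ju_j$ and $\Theta(t)=\Theta_j(t/\eps_j)$. The asserted bounds then hold for $\hat u_j:=\eps_j^{-1}(R^T(y-y_0)-\mathrm{id})$. We have $u_j=R\hat u_j+\ell_j$, where $\ell_j$ is affine with gradient $(R-I)/\eps_j$. Since $\ell_j$ is bounded in $\Lrm^1(U')$, its coefficients are bounded. Hence $u_j$ is bounded in $\Lrm^1(U)$, and
\[
  |\nabla u_j-\nabla\hat u_j|\leq C+C\eps_j|\nabla\hat u_j|\leq C\bigl(1+\omega_j(\nabla\hat u_j)\bigr).
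\]
By~\eqref{eq:n}, $n_j(\nabla u_j)\leq C(1+n_j(\nabla\hat u_j))$.
\end{proof}

\begin{lemma}\label{lem:modular}
Let $u_j$ be Lipschitz, $u_j\to u$ in $\Lrm^1(U)$ and $\sup_j\int_Un_j(\nabla u_j)\dd x<\infty$. For compact $\Sigma\subset U$, continuous $w\colon\Sigma\to\R^d$ and $\lambda>0$,
\[
  \limsup_{j\to\infty}\int_\Sigma\Theta_j(\lambda|u_j-w|)\dd x\leq L\lambda\int_\Sigma|u-w|\dd x.
\]
\end{lemma}

\begin{proof}
We use the averages of radial components which go back to Kohn, cf.~\cite{ACD97}:
\[
  T_rv(x):=\frac{d}{|B(0,r)|}\int_{B(0,r)}\frac{z\otimes z}{|z|^2}\,v(x+z)\dd z.
\]
They reproduce constants, so $T_ru\to u$ in $\Lrm^1(\Sigma)$ as $r\to0$. For almost all $x$ and $z$,
\[
  z\cdot\bigl(u_j(x+z)-u_j(x)\bigr)=\int_0^1z\cdot\Ecal u_j(x+tz)z\dd t.
\]
For small $r$, Jensen's inequality and~\eqref{eq:doubling} thus give
\[
  \int_\Sigma\Theta_j(\lambda|u_j-T_ru_j|)\dd x\leq d\lambda r\int_U\Theta_j(|\Ecal u_j|)\dd x\leq C\lambda r.
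\]
For fixed $r$, the functions $T_ru_j$ converge uniformly on $\Sigma$ to the bounded function $T_ru$. Hence $\Theta_j(\lambda|T_ru_j-w|)\to\lambda|T_ru-w|$ uniformly. Combine the two facts, and let $j\to\infty$ and then $r\to0$.
\end{proof}

\subsection{The limit density}

By (A2) the functions $\Q f_j$ are locally uniformly bounded, hence locally equi-Lipschitz. From now on we assume, after passing to a subsequence, that
\[
  g_j:=\Q f_j\to g\qquad\text{locally uniformly on $\Mat$.}
\]
The limit $g$ is quasiconvex, and by Lemma~\ref{lem:rotations} it depends only on the symmetric part. For $\varphi\in\Wrm_0^{1,\infty}(Y;\R^d)$ we have $s_j(A)\leq C\int_Ys_j(A+\nabla\varphi)\dd x$, by~\eqref{eq:BDrigidity} if $\eps_j>0$ and by Jensen's inequality if $\eps_j=0$. Therefore
\begin{equation}\label{eq:ggrowth}
  c|A|-L\leq g(A)\leq L(1+|A|),\qquad A\in\Sym.
\end{equation}
Put $\gamma(P):=\lim_{t\to\infty}g(tP)/t$ for $P\in\Lambda$. The set $K$ of Lemma~\ref{lem:deficiency} is then the set~\eqref{eq:K}, and by~\eqref{eq:ggrowth} it is a neighborhood of the origin. With $h:=h_K$ we have
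\begin{equation}\label{eq:gh}
  g(A+B)\leq g(A)+h(B),\qquad h=\gamma\text{ on $\Lambda$.}
\end{equation}
Indeed, $h\leq\gamma$ on $\Lambda$ by definition, and the first inequality gives the converse.

\section{A lower bound by blow-up}\label{sc:blowup}

The argument of this section adapts the blow-up method of Fonseca and M\"uller~\cite{FM92} and the averaging over parallelotopes of~\cite{Rin11} to varying integrands. It does not use the convergence $f_j\to f$. We first recall the structure of singular blow-ups, see~\cite[Section~4]{Rin11} and~\cite{DR20}, with a short proof of the case that we need.

\begin{lemma}\label{lem:structure}
Let $w\in\Crm^\infty(\R^d;\R^d)$ satisfy $\Ecal w=\phi\,a\odot b$ with $\phi\geq0$ and $a,b\neq0$. Then, up to a rigid deformation, $w(x)=H_1(x\cdot a)b+H_2(x\cdot b)a$ with smooth functions $H_1,H_2$.
\end{lemma}

\begin{proof}
Replacing $w$ by $Gw(G^Tx)$ with a suitable invertible $G$, we may assume that $a\odot b$ is $\mathrm{e}_1\odot\mathrm{e}_2$ or $\pm\mathrm{e}_1\odot\mathrm{e}_1$. The field $e=\Ecal w$ satisfies
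\[
  \partial_{kl}e_{im}+\partial_{im}e_{kl}=\partial_{ml}e_{ik}+\partial_{ik}e_{ml}.
\]
In the first case this gives $\partial_{12}\phi=0$, and $\partial_{kl}\phi=0$ for $k,l\geq3$. A non-negative affine function is constant, so $\phi=\phi_1(x_1)+\phi_2(x_2)$. In the second case $\partial_{kl}\phi=0$ for $k,l\geq2$, so $\phi=\phi_1(x_1)$, and we set $\phi_2:=0$. Take for $H_1,H_2$ primitives of $\phi_1,\phi_2$.
\end{proof}

\begin{proposition}\label{prop:liminf}
Let $U$ be a bounded Lipschitz domain, and let $u_j\to u$ in $\Lrm^1(U)$, where the $u_j$ are Lipschitz and $\sup_j\int_Uf_j(\nabla u_j)\dd x<\infty$. Then $u\in\BD(U)$, and every weak* limit point $\lambda$ of the measures $f_j(\nabla u_j)\Lcal^d$ on $U$ satisfies
\[
  \lambda\geq g(\Ecal u)\,\Lcal^d+h(E^su).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compact}, $u\in\BD(U)$. Passing to a subsequence, we may assume that $f_j(\nabla u_j)\Lcal^d$ converges weakly* to $\lambda$, and $(1+n_j(\nabla u_j))\Lcal^d$ to a finite measure $\mu$.

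\emph{Step 1.} Let $Z'\Subset Z\Subset U$ be open parallelotopes and $\Sigma:=\overline Z\setminus Z'$. Let $\chi\in\Crm_c^\infty(Z;[0,1])$ equal $1$ on $Z'$. Suppose that $w$ is smooth and that $w(x)-Ax$ takes the same values on opposite faces of $Z$. We claim that
\begin{equation}\label{eq:cell}
  |Z|\,g(A)\leq\lambda(\overline Z)+C\Bigl[\mu(\Sigma)+\int_\Sigma|\Ecal w|\dd x+\|\nabla\chi\|_\infty\int_\Sigma|u-w|\dd x\Bigr]
\end{equation}
with $C=C(d,L)$. For $v_j:=\chi u_j+(1-\chi)w$, the map $v_j-Ax$ has a periodic Lipschitz extension. Hence $|Z|g_j(A)\leq\int_Zg_j(\nabla v_j)\dd x$. On $Z'$ the integrand is at most $f_j(\nabla u_j)$. On $\Sigma$, by (A2) and~\eqref{eq:n}, it is at most
\[
  C\bigl[1+n_j(\nabla u_j)+n_j(\nabla w)+\Theta_j(\|\nabla\chi\|_\infty|u_j-w|)\bigr].
\]
Lemma~\ref{lem:modular} now gives~\eqref{eq:cell}.

\emph{Step 2.} Let $\pi$ be either $\Lcal^d$ (the regular case) or $|E^su|$ (the singular case). At $\pi$-almost every $x_0\in U$ there is a non-zero tangent measure~\cite[Theorem~2.5]{Pre87}. That is, there are $r_n\to0$ and $c_n>0$ such that the measures $c_n\pi(x_0+r_n\,\cdot\,)$ converge locally weakly* in $\R^d$ to some $\tau\neq0$. In the regular case we take $c_n=r_n^{-d}$ and $\tau=\Lcal^d$.

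Let $P,\alpha,\beta$ be the densities of $Eu,\lambda,\mu$ with respect to $\pi$ at $x_0$. By the Besicovitch differentiation theorem, for $\pi$-almost every $x_0$ the same rescalings of $Eu,\lambda,\mu$ converge to $P\tau,\alpha\tau,\beta\tau$. Put $t_n:=(c_nr_n^d)^{-1}$. In the regular case $t_n=1$. In the singular case we may assume that $\pi(B(x_0,r))/r^d\to\infty$, so that $t_n\to\infty$. By~\cite[Theorem~1.7]{DR16} we may then also assume that $P=a\odot b$. We have to show that $\alpha\geq g(P)$ in the regular case and $\alpha\geq\gamma(P)$ in the singular case.

The maps $U_n(y):=u(x_0+r_ny)/(t_nr_n)$ satisfy $EU_n=c_nEu(x_0+r_n\,\cdot\,)$. Along a subsequence, and with suitable rigid deformations $\ell_n$, we thus have $U_n-\ell_n\to v$ in $\Lrm^1_{\mathrm{loc}}(\R^d)$, where $Ev=P\tau$. Let $w:=v*\eta_r$ and $\tau_r:=(\tau*\eta_r)\Lcal^d$. In the regular case $w$ is affine, and in the singular case Lemma~\ref{lem:structure} applies to it.

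Choose a basis $\xi_1,\dots,\xi_d$ of $\R^d$. In the singular case let it contain $a$, and also $b$ unless $b$ is parallel to $a$. Put $Z:=\{y : |y\cdot\xi_i|<R\text{ for all }i\}$, with $R$ such that $\tau(Z)>0$ and $\tau(\partial Z)=0$. A function of $y\cdot\xi_i$ alone takes the same values on opposite faces of $Z$ after subtraction of a linear function. Hence the same is true of $w(y)-A_ry$ for some matrix $A_r$. Integrating over $Z$ gives $|Z|\sym A_r=\tau_r(Z)P$.

Apply~\eqref{eq:cell} on $x_0+r_nZ$, with the rescaled cut-off function and the map $t_nr_n(w+\ell_n)((x-x_0)/r_n)$. Multiplying by $c_n$ and letting $n\to\infty$, we find
\[
  \lim_{n\to\infty}\frac{|Z|}{t_n}\,g\Bigl(t_n\frac{\tau_r(Z)}{|Z|}P\Bigr)
  \leq\alpha\tau(Z)+C\Bigl[\beta\tau(\Sigma)+|P|\tau_r(\Sigma)+\|\nabla\chi\|_\infty\int_\Sigma|v-w|\dd y\Bigr].
\]
The left-hand side is $\tau(Z)g(P)$ in the regular case and $\tau_r(Z)\gamma(P)$ in the singular case. Let $r\to0$ and then $Z'\uparrow Z$. The bracket tends to zero and $\tau_r(Z)\to\tau(Z)$, which proves the claim.
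\end{proof}

\section{Replacement of concentrations}\label{sc:replacement}

This section contains the core of the paper.

\begin{theorem}\label{thm:density}
If $f_j\to f$ locally uniformly on $\Sym$, then $g=\SQ(f\infc h)$.
\end{theorem}

All cubes below are parallel to the axes. Let $D$ be a cube, $\Scal$ an at most countable family of disjoint subcubes with union $S$, and $w$ a Lipschitz map on $D$. We define the \textbf{defect}
\[
  \Delta(w,D,\Scal):=\int_{D\setminus S}|\Ecal w|\dd x+\biggl[\,\sum_{D'\in\Scal}\Bigl|\int_{D'}\Ecal w\dd x\Bigr|-\Bigl|\int_S\Ecal w\dd x\Bigr|\,\biggr].
\]
Both terms are non-negative. The first measures the strain outside the subcubes, and the second the cancellation between different subcubes. The defect says nothing about oscillations of $\Ecal w$ inside a subcube.

\subsection{Cubes with small defect}

The use of a multiplier together with its weak-type estimate in the following proof comes from~\cite{DR16}. The additional point is that an error of order one in $\Lrm^1$ is harmless if it has mean zero on cubes of small total volume.

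\begin{lemma}\label{lem:cone}
Let $w_j\colon Y\to\R^d$ be Lipschitz, with $\int_Y|\Ecal w_j|\dd x\leq1$ and $w_j\to w$ in $\Lrm^1(Y)$. Let $\Scal_j$ be families of disjoint subcubes, with unions $S_j$, such that
\begin{equation}\label{eq:smalldefect}
  |S_j|\to0,\qquad\Delta(w_j,Y,\Scal_j)\to0.
\end{equation}
Then $Ew=P\nu$ for some $P\in\Lambda$ and some finite positive measure $\nu$ on $Y$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\bar e_j$ be equal to the mean of $\Ecal w_j$ on each cube of $\Scal_j$, and to zero outside $S_j$. Put $\nu_j:=|\bar e_j|$. Write $\int\bar e_j=|\int\bar e_j|\,P_j$ with $|P_j|=1$. Along a subsequence, $P_j\to P$, and $\nu_j\Lcal^d$ converges weakly* in $Y$ to a measure $\nu$. By~\eqref{eq:smalldefect}, $\int(\nu_j-P:\bar e_j)\dd x\to0$. Since
\[
  |\bar e_j-P\nu_j|^2=2\nu_j(\nu_j-P:\bar e_j),
\]
the Cauchy--Schwarz inequality gives $\|\bar e_j-P\nu_j\|_{\Lrm^1}\to0$. Therefore
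\begin{equation}\label{eq:split}
  \Ecal w_j=P\nu_j+b_j+r_j,\qquad b_j:=(\Ecal w_j-\bar e_j)\mathbf 1_{S_j},\qquad\|r_j\|_{\Lrm^1}\to0.
\end{equation}
Here $\|b_j\|_{\Lrm^1}\leq2$, and $b_j$ has mean zero on each cube of $\Scal_j$. These cubes have side at most $|S_j|^{1/d}$, so $b_j\to0$ weakly* as measures. Thus $Ew=P\nu$. It remains to show that $\nu=0$ if $P\notin\Lambda$, in which case we may replace $P$ by $0$.

\emph{Step 2.} Let $P\notin\Lambda$. For $\xi\neq0$, the component $N(\xi)$ of $P$ orthogonal to the $d$-dimensional space $\{a\odot\xi : a\in\R^d\}$ is non-zero. Hence $M:=N/|N|^2$ is smooth and $0$-homogeneous, with
\[
  M(\xi):P=1,\qquad M(\xi):(a\odot\xi)=0.
\]
Define $\Tcal$ by $\widehat{\Tcal z}=M:\hat z$. This operator is bounded on $\Lrm^p$ for $1<p<\infty$ and is of weak type $(1,1)$. Away from the origin its kernel $k$ satisfies $|\nabla k(x)|\leq C|x|^{-d-1}$, see~\cite{Ste70}.

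Fix $\chi\in\Crm_c^\infty(Y)$. Let $\tilde b_j$ be obtained from $\chi b_j$ by replacing $\chi$, on each cube of $\Scal_j$, by its value at the center. Since $\Tcal(\Ecal(\chi w_j))=0$, equation~\eqref{eq:split} yields
\begin{equation}\label{eq:multiplier}
  \chi\nu_j+\Tcal\tilde b_j+\Tcal\tilde r_j+\Tcal(w\odot\nabla\chi)=0,
\end{equation}
where $\tilde r_j:=\chi r_j+(\chi b_j-\tilde b_j)+(w_j-w)\odot\nabla\chi$ tends to zero in $\Lrm^1$. All these functions lie in $\Lrm^{d/(d-1)}$.

The first term in~\eqref{eq:multiplier} tends to zero in measure because it vanishes outside $S_j$. The third does so by the weak-type estimate. For the second, let $S_j^R$ be the union of the concentric $R$-fold dilates of the cubes of $\Scal_j$, with $R$ large. The mean-zero property and the kernel bound give
\[
  \int_{\R^d\setminus S_j^R}|\Tcal\tilde b_j|\dd x\leq\frac CR\|\tilde b_j\|_{\Lrm^1},\qquad|S_j^R|\leq R^d|S_j|\to0.
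\]
As $R$ is arbitrary, $\Tcal\tilde b_j\to0$ in measure too.

Consequently $\Tcal(w\odot\nabla\chi)=0$, that is, $M:\widehat{w\odot\nabla\chi}=0$. Taking the Fourier transform of $E(\chi w)=P\chi\nu+w\odot\nabla\chi$ and multiplying by $M$, we obtain $\widehat{\chi\nu}=0$ almost everywhere. Since $\chi$ was arbitrary, $\nu=0$.
\end{proof}

For a cube $D$ and $\kappa\in(0,1)$, let $D^\kappa$ be the boundary layer that remains when the concentric cube with $1-\kappa$ times the side length is removed. Put $c_0:=\max_{|B|=1}h(B)$ and
\[
  H(w,D):=\inf\Bigl\{\int_Dh(\Ecal v)\dd x : v\in w+\Wrm_0^{1,\infty}(D;\R^d)\Bigr\}.
\]

\begin{lemma}[Replacement]\label{lem:replacement}
Let $t_j\to\infty$ with $t_j\eps_j\to0$ and $t_j/R_j\to0$. Set $\tilde f_j(A):=f_j(t_jA)/t_j$ and $\tilde n_j(A):=n_j(t_jA)/t_j$. Let $w_j\colon Y\to\R^d$ be Lipschitz maps with
\[
  \int_Y\tilde f_j(\nabla w_j)+\tilde n_j(\nabla w_j)\dd x\leq1,
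\]
and suppose that~\eqref{eq:smalldefect} holds for some families $\Scal_j$. Then, for each $\kappa\in(0,1)$,
\[
  \limsup_{j\to\infty}\Bigl[H(w_j,Y)-\int_Y\tilde f_j(\nabla w_j)\dd x-c_0\int_{Y^\kappa}|\Ecal w_j|\dd x\Bigr]\leq0.
\]
\end{lemma}

\begin{proof}
We may assume that the upper limit is a limit, and then pass to subsequences freely.

\emph{Step 1.} After discarding finitely many terms, $(\tilde f_j)$ is admissible, with $\tilde\eps_j=t_j\eps_j$ and $\tilde\Theta_j(t)=\Theta_j(t_jt)/t_j$. Its gauges are $\tilde\omega_j(A)=\omega_j(t_jA)/t_j$ and $\tilde n_j$. Along a subsequence, $\Q\tilde f_j=g_j(t_j\,\cdot\,)/t_j$ converges to some $\tilde g$. For $0<t\leq t_j$, rank-one convexity and $g_j(0)\geq0$ give
\[
  \frac{g_j(t_j\,a\otimes b)}{t_j}\geq\frac{g_j(t\,a\otimes b)-g_j(0)}{t}.
\]
Letting $j\to\infty$ and then $t\to\infty$, we find
\begin{equation}\label{eq:gtilde}
  \tilde g\geq\gamma=h\qquad\text{on $\Lambda$.}
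\end{equation}

\emph{Step 2.} Let $W_j$ be the skew-symmetric part of $\int_Y\nabla w_j\dd x$. Choose $\ell_j(x)=W_jx+z_j$ such that $w_j-\ell_j$ has mean zero. By~\eqref{eq:poincare} we may assume that $w_j-\ell_j\to w$ in $\Lrm^1(Y)$. Lemma~\ref{lem:cone} gives $Ew=P\nu$ with $P\in\Lambda$.

The matrices $W_j$ may be unbounded, so we remove them by a change of frame. By Jensen's inequality $\tilde\omega_j(W_j)\leq C$, and hence $\tilde\eps_j|W_j|^2\to0$ by Lemma~\ref{lem:rotations}. If $\tilde\eps_j=0$, put $\hat w_j:=w_j-\ell_j$. Otherwise put
\begin{align*}
  \hat w_j(x)&:=\tilde\eps_j^{-1}\Bigl[\mathrm{e}^{-\tilde\eps_jW_j}\bigl(x+\tilde\eps_j(w_j(x)-z_j)\bigr)-x\Bigr]\\
  &\phantom{:}=\mathrm{e}^{-\tilde\eps_jW_j}(w_j-\ell_j)(x)+O(\tilde\eps_j|W_j|^2).
\end{align*}
Then $\hat w_j\to w$ in $\Lrm^1(Y)$, and $\tilde f_j(\nabla\hat w_j)=\tilde f_j(\nabla w_j)$ by (A1). Proposition~\ref{prop:liminf} for the sequence $(\tilde f_j)$, together with~\eqref{eq:gtilde}, gives
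\begin{equation}\label{eq:celllower}
  \liminf_{j\to\infty}\int_Y\tilde f_j(\nabla w_j)\dd x\geq h(P)\,\nu(Y).
\end{equation}

\emph{Step 3.} Take $\chi\in\Crm_c^\infty(Y;[0,1])$ with $\chi=1$ on $Y\setminus Y^\kappa$. For small $r$, the map $v_j:=\chi(\ell_j+w*\eta_r)+(1-\chi)w_j$ is a competitor for $H(w_j,Y)$, and
\[
  \Ecal v_j=\chi\,(\nu*\eta_r)P+(1-\chi)\Ecal w_j+\bigl(w*\eta_r-(w_j-\ell_j)\bigr)\odot\nabla\chi.
\]
Since $h$ is sublinear and non-negative,
\[
  H(w_j,Y)\leq h(P)\nu(Y)+c_0\int_{Y^\kappa}|\Ecal w_j|\dd x+C_\chi\|w*\eta_r-(w_j-\ell_j)\|_{\Lrm^1(\supp\chi)}.
\]
Combine this with~\eqref{eq:celllower}, and let $j\to\infty$ and then $r\to0$.
\end{proof}

\subsection{Selection of good cubes}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Write $\bar f:=\SQ(f\infc h)$. From $g\leq f$ and~\eqref{eq:gh} we get $g\leq f\infc h$, and so $g\leq\bar f$. For the converse we use only that $\bar f$ is quasiconvex and that
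\begin{equation}\label{eq:fbar}
  \bar f\leq f,\qquad\bar f\leq f(0)+h.
\end{equation}

Fix $A\in\Sym$ and $\kappa\in(0,1)$. Choose $u_j=Ax+\varphi_j$ with $\varphi_j\in\Wrm_0^{1,\infty}(Y;\R^d)$ and $\int_Yf_j(\nabla u_j)\dd x\to g(A)$. Set
\[
  m_j:=f_j(\nabla u_j)+n_j(\nabla u_j).
\]
Lemma~\ref{lem:compact}, applied to the extension of $u_j$ by $Ax$ to a larger cube, shows that $\int_Ym_j\dd x\leq C$. From here on we extend $\varphi_j$ and $m_j$ periodically, and take all integrals, measures and sums over the torus $\R^d/\mathbb Z^d$. The constants $C$ do not depend on $\kappa$.

By~\eqref{eq:uniform} we can choose integers $N=N_j\to\infty$ so slowly that $T_j:=N^N$ satisfies
\begin{equation}\label{eq:slow}
  T_j\eps_j\to0,\qquad T_j/R_j\to0,\qquad\sup_{n_j(B)\leq T_j}|f_j(B)-f(\sym B)|\to0.
\end{equation}
In Steps 1--3 we fix a large $j$ and write $m=m_j$ and $e=\Ecal u_j$. Note that $|e|\leq m$.

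\emph{Step 1: Whitney cubes.} For $k=1,\dots,N+1$, let $O_k$ be the open set where the centered Hardy--Littlewood maximal function of $m$ exceeds $N^k$. These sets decrease in $k$, and
\begin{equation}\label{eq:weak}
  |O_k|\leq CN^{-k}<1,\qquad m\leq N^k\quad\text{a.e.\ outside $O_k$.}
\end{equation}
For $z\in[0,1)^d$, consider the half-open dyadic cubes of side at most $1$, translated by $z$. Let $\Wcal_k$ consist of the maximal such cubes $D$ with $\diam D\leq\dist(D,O_k^c)$. They partition $O_k$, and every cube of $\Wcal_{k+1}$ lies in a cube of $\Wcal_k$. No cube of side $1$ qualifies, so by maximality
\begin{equation}\label{eq:whitney}
  \diam D\leq\dist(x,O_k^c)\leq4\diam D\qquad\text{for $x\in D\in\Wcal_k$.}
\end{equation}
Thus $D$ lies in a ball of comparable size centered outside $O_k$, and
\begin{equation}\label{eq:average}
  \int_Dm\dd x\leq CN^k|D|\qquad\text{for $D\in\Wcal_k$.}
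\end{equation}
For $D\in\Wcal_k$ and $k\leq N$, let $\Delta(D)$ be the defect of $u_j$ on $D$ with respect to the cubes of $\Wcal_{k+1}$ contained in $D$.

\emph{Step 2: Choice of the level and of the grid.} Put $V_k:=\sum_{D\in\Wcal_k}|\int_De\dd x|$, so that $0\leq V_k\leq\|e\|_{\Lrm^1}$. By the triangle inequality,
\[
  \sum_{D\in\Wcal_k}\Delta(D)\leq2\int_{O_k\setminus O_{k+1}}|e|\dd x+V_{k+1}-V_k.
\]
For every $z$, the sum of the right-hand side over $k=1,\dots,N$ is at most $3\|e\|_{\Lrm^1}$.

Next fix $k$ and $x\in O_k$. By~\eqref{eq:whitney}, the cube of $\Wcal_k$ that contains $x$ has one of at most three side lengths, and these do not depend on $z$. For each side length, the set of $z$ for which $x$ lies in the $\kappa$-layer of its cube has measure at most $d\kappa$. Hence the mean over $z$ of $\sum_{D\in\Wcal_k}\int_{D^\kappa}|e|\dd x$ is at most $3d\kappa\|e\|_{\Lrm^1}$.

Averaging over $k$ and $z$, we find $k\leq N$ and $z$ such that
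\begin{equation}\label{eq:choice}
  \sum_{D\in\Wcal_k}\Delta(D)\leq\frac CN,\qquad\sum_{D\in\Wcal_k}\int_{D^\kappa}|e|\dd x\leq C\kappa.
\end{equation}

\emph{Step 3: Good cubes.} Call $D\in\Wcal_k$ \textbf{good} if
\[
  \int_Dm\dd x\geq N^{1/2}|D|,\qquad|D\cap O_{k+1}|\leq N^{-1/2}|D|,\qquad\Delta(D)\leq N^{-1/2}\int_Dm\dd x.
\]
We estimate the integral of $m$ over the other cubes. Those that violate the first condition contribute at most $N^{1/2}|O_k|$. By~\eqref{eq:average}, those that violate the second contribute at most $CN^{k+1/2}|O_{k+1}|$. Those that violate the third contribute at most $N^{1/2}\sum_D\Delta(D)$. By~\eqref{eq:weak} and~\eqref{eq:choice}, each of these numbers is at most $CN^{-1/2}$. Hence there is a finite family $\Gcal_j$ of good cubes, with union $G_j$, such that
\begin{equation}\label{eq:rest}
  \int_{O_k\setminus G_j}m\dd x\leq CN^{-1/2}.
\end{equation}

\emph{Step 4: Replacement in the good cubes.} We claim that there are numbers $0\leq\delta_j\to0$ such that for all $D\in\Gcal_j$,
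\begin{equation}\label{eq:good}
  H(u_j,D)\leq\int_Df_j(\nabla u_j)\dd x+c_0\int_{D^\kappa}|\Ecal u_j|\dd x+\delta_j\int_Dm_j\dd x.
\end{equation}
Otherwise, along a subsequence,~\eqref{eq:good} fails with a fixed $\delta>0$ in place of $\delta_j$ on cubes $D_j\in\Gcal_j$, whose interiors we write as $x_j+l_jY$. Let $t_j$ be the mean of $m_j$ on $D_j$. Then $N_j^{1/2}\leq t_j\leq CT_j$. Put
\[
  w_j(y):=\frac{u_j(x_j+l_jy)}{t_jl_j},\qquad y\in Y,
\]
and let $\Scal_j$ consist of the correspondingly rescaled cubes of $\Wcal_{k+1}$ in $D_j$. This rescaling divides all the energies, as well as the defect, by $\int_{D_j}m_j\dd x$. By~\eqref{eq:slow} and the definition of good cubes, the hypotheses of Lemma~\ref{lem:replacement} are satisfied. The bracket in its conclusion is at least $\delta$, which is a contradiction.

\emph{Step 5: Conclusion.} On each of the finitely many cubes $D\in\Gcal_j$, replace $u_j$ by a competitor for $H(u_j,D)$. The resulting map is $Ax$ plus a periodic Lipschitz map, so we may use it to test the quasiconvexity of $\bar f$. We apply the first bound of~\eqref{eq:fbar} outside $O_k$ and the second inside. Taking the infimum over the competitors gives
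\[
  \bar f(A)\leq\int_{O_k^c}f(\Ecal u_j)\dd x+f(0)|O_k|+c_0\int_{O_k\setminus G_j}|\Ecal u_j|\dd x+\sum_{D\in\Gcal_j}H(u_j,D).
\]
Outside $O_k$ we have $n_j(\nabla u_j)\leq T_j$ almost everywhere. By~\eqref{eq:slow}, the first integrand therefore differs from $f_j(\nabla u_j)$ by a uniformly small amount. The second and third terms tend to zero by~\eqref{eq:weak} and~\eqref{eq:rest}. For the last term we use~\eqref{eq:good} and~\eqref{eq:choice}. Altogether,
\[
  \bar f(A)\leq\lim_{j\to\infty}\int_Yf_j(\nabla u_j)\dd x+C\kappa=g(A)+C\kappa.
\]
Now let $\kappa\to0$.
\end{proof}

\section{$\Gamma$-convergence and linearization}\label{sc:gamma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The properties of $K$ were shown at the end of Section~\ref{sc:rigidity}, and~\eqref{eq:formula} is Theorem~\ref{thm:density}. Thus $g=\bar f$.

\emph{Step 1: Compactness and lower bounds.} The lower bound in (i) follows from Proposition~\ref{prop:liminf} with $U=\Omega$. In (ii), extend the maps by $u_0$ to a ball $U\Supset\Omega$. By~\eqref{eq:uniform}, $f_j(\nabla u_0)$ is uniformly bounded on $U$. Lemma~\ref{lem:compact}, with $U'\subset U\setminus\overline\Omega$, gives the bound in $\BD(\Omega)$. The symmetrized derivative of the extended limit has the part $(u-u_0)\odot n_\Omega\,\Hcal^{d-1}$ on $\partial\Omega$. The energy outside $\Omega$ has bounded density, so it does not contribute to $\lambda(\overline\Omega)$. The lower bound follows by evaluating the inequality of Proposition~\ref{prop:liminf} on $\overline\Omega$.

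\emph{Step 2: Upper bounds.} By~\eqref{eq:relax} and $g_j\to g$, the upper $\Gamma$-limit at $v\in\Crm^\infty(\overline\Omega;\R^d)$ is at most $\int_\Omega g(\Ecal v)\dd x$. The same holds in case (ii) if $v=u_0$ on $\partial\Omega$. Upper $\Gamma$-limits are lower semicontinuous, so it suffices to approximate $u\in\BD(\Omega)$ in energy by such maps.

Set $u_0:=0$ in case (i), and let $w\in\BD(\R^d)$ be the extension of $u-u_0$ by zero. Since $\Omega$ is Lipschitz, there are a finite smooth partition of unity $(\zeta_i)$ near $\overline\Omega$ and vectors $z_i$ with the following property: for small $r$, all translations by vectors in $\overline{B(rz_i,r)}$ move the points of $\overline\Omega$ near $\supp\zeta_i$ into $\Omega$. Put $\eta_r^i:=\eta_r(\cdot+rz_i)$ in case (i) and $\eta_r^i:=\eta_r(\cdot-rz_i)$ in case (ii), and define
\[
  v_r:=u_0+\sum_i(\zeta_iw)*\eta^i_r.
\]
Then $v_r\to u$ in $\Lrm^1(\Omega)$. In case (i), the convolutions evaluated in $\Omega$ involve only points of $\Omega$. In case (ii), $v_r-u_0$ has compact support in $\Omega$. As $\sum_i\nabla\zeta_i=0$ on $\overline\Omega$, we have
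\[
  \Ecal v_r=e_r+\sum_i(\zeta_iE^sw)*\eta_r^i,\qquad e_r\to\Ecal u\text{ in $\Lrm^1(\Omega)$.}
\]
By~\eqref{eq:gh}, the sublinearity of $h$ and the Lipschitz continuity of $g$,
\[
  \limsup_{r\to0}\int_\Omega g(\Ecal v_r)\dd x\leq\int_\Omega g(\Ecal u)\dd x+h(E^sw)(X),
\]
where $X=\Omega$ in case (i) and $X=\overline\Omega$ in case (ii). This is the required bound.
\end{proof}

As usual, part (ii) implies that the infima converge and that almost minimizers subconverge to minimizers of the limit. A constant sequence $f_j=f$ gives back the lower semicontinuity and relaxation theorems of~\cite{Rin11,ADR20} for coercive integrands that do not depend on $x$.

\begin{remark}[All such densities occur]\label{rem:converse}
Let $f\geq0$ be continuous on $\Sym$ with $f(A)\geq c|A|-C$. Let $K$ be a compact neighborhood of the origin which is an intersection of half-spaces with normals in $\Lambda$. Put $p:=\SQ(f\infc h_K)$, $\eps_j:=0$ and
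\[
  f_j(A):=\min\bigl\{f(A),\ p(A)+(j-|A|)^+\bigr\},\qquad A\in\Sym.
\]
Then $f_j\to f$ locally uniformly and $p\leq\Q f_j\leq p+j$. Lemma~\ref{lem:deficiency}, with $\gamma=h_K$ on $\Lambda$, gives $\Q f_j\leq f\infc h_K$. Hence $\Q f_j=p$, and $(f_j)$ is admissible with limit density $p$.
\end{remark}

We now turn to finite elasticity. The function $\psi$ below allows for a response that is quadratic at strains much smaller than $\eps$, as with $\psi(t)=\sqrt{1+t^2}-1$.

\begin{corollary}[Linearization at linear growth]\label{cor:lin}
Let $W\colon\Mat\to[0,\infty)$ be continuous, with $W(RF)=W(F)$ for $R\in\SO(d)$. Suppose that for some $q\geq1$,
\[
  c(\varrho+\varrho^q)\leq W\leq C(\varrho+\varrho^q),
\]
and that $W(I+\eps A)/\eps\to W_0(A)$ locally uniformly on $\Sym$ as $\eps\downarrow0$. Let $\psi\colon[0,\infty)\to[0,\infty)$ be continuous, with $\psi(t)/t\to1$ as $t\to\infty$. Then the conclusions of Theorem~\ref{thm:main} hold, without passing to a subsequence, for the functionals
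\[
  \int_\Omega\psi\Bigl(\frac{W(I+\eps\nabla u)}{\eps}\Bigr)\dd x,\qquad\eps\downarrow0,
\]
with $f=\psi\circ W_0$ and
\[
  K=\bigl\{\sigma\in\Sym : a\cdot\sigma b\leq\Q W(I+a\otimes b)\text{ for all $a,b\in\R^d$}\bigr\}.
\]
In particular, taking $\psi(t)=t$, the envelope $\Q W$ has one-sided directional derivatives at the identity:
\[
  \lim_{\eps\downarrow0}\frac{\Q W(I+\eps A)}{\eps}=\SQ(W_0\infc h_K)(\sym A).
\]
This density equals the relaxed formal linearization $\SQ W_0$ if and only if
\begin{equation}\label{eq:criterion}
  \SQ W_0(a\odot b)\leq\Q W(I+a\otimes b)\qquad\text{for all $a,b\in\R^d$.}
\end{equation}
\end{corollary}

\begin{proof}
Along any sequence $\eps_j\downarrow0$ the integrands are admissible, with $\Theta_j(t)=\max\{t,\eps_j^{q-1}t^q\}$. For each $\delta\in(0,1)$ we have $|\psi(t)-t|\leq\delta t+C_\delta$. Hence $\Q f_j(A)$ lies between the two numbers $(1\pm\delta)\Q W(I+\eps_jA)/\eps_j\pm C_\delta$. The function $s\mapsto\Q W(I+s\,a\otimes b)$ is convex and vanishes at $0$. It follows that
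\[
  \gamma(a\odot b)=\inf_{s>0}\frac{\Q W(I+s\,a\otimes b)}{s}.
\]
This gives the formula for $K$. As $K$ does not depend on the subsequence, the whole family converges.

Both $W_0$ and $\SQ W_0$ are positively $1$-homogeneous. If~\eqref{eq:criterion} holds, then $\SQ W_0\leq\gamma$ on $\Lambda$. Lemma~\ref{lem:deficiency} gives $\SQ W_0\leq W_0\infc h_K\leq W_0$, so the two envelopes agree. Conversely, if they agree, then $\SQ W_0(a\odot b)\leq h_K(a\odot b)\leq\Q W(I+a\otimes b)$.
\end{proof}

\begin{example}[The formal linearization can be wrong]
Let $W=\dist(\cdot,\SO(d))$ and $\psi(t)=t$, so that $W_0(A)=|A|$. The limit density is the convex function $\bar f=|\cdot|\infc h_K$. Consider the rank-one connected matrices
\[
  F_\pm:=I+\Bigl(-\frac32\,\mathrm{e}_1\pm\frac{\sqrt3}{2}\,\mathrm{e}_2\Bigr)\otimes\mathrm{e}_1.
\]
They have distance $\sqrt2$ from the rotations through $\pm\pi/3$ in the $(\mathrm{e}_1,\mathrm{e}_2)$-plane. Hence $\Q W(I-\frac32\mathrm{e}_1\otimes\mathrm{e}_1)\leq\sqrt2$, and
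\[
  \bar f(-\mathrm{e}_1\otimes\mathrm{e}_1)\leq\frac{2\sqrt2}{3}<1.
\]
On the other hand, $W$ is bounded below by the distance to the convex set of matrices of operator norm at most $1$. This gives $\bar f(A)=|A|$ for positive semidefinite $A$. So the $\Gamma$-limit of $\eps^{-1}\int_\Omega\dist(I+\eps\nabla u,\SO(d))\dd x$ is not $|Eu|(\Omega)$, and it distinguishes tension from compression.

The matrices $F_\pm$ reverse orientation, but the phenomenon does not depend on this. Condition~\eqref{eq:criterion} fails whenever $W(I+\mathrm{e}_1\otimes\mathrm{e}_2)<\SQ W_0(\mathrm{e}_1\odot\mathrm{e}_2)$, which can be arranged without changing $W$ near $\SO(d)$.
\end{example}

\begin{example}[Damage in a non-convex material]
Let $f\geq0$ be any continuous function on $\Sym$ with $f(A)\geq c|A|^2-C$, for instance a multi-well energy. Let $\beta(A):=(\mathbf BA:A)^{1/2}$ with a positive definite tensor $\mathbf B$. For $\eps_j=0$ and $\delta_j\downarrow0$ consider
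\[
  f_j(A):=\min\Bigl\{f(A),\ \frac{\delta_j}{2}\beta(A)^2+\frac1{2\delta_j}\Bigr\}.
\]
This sequence is admissible with $\Theta_j(t)=\max\{t,\delta_jt^2\}$. Only the upper bound for $|A|\leq1/\delta_j$ needs an argument: $0\leq\Q f_j\leq C/\delta_j$ on $B(0,2/\delta_j)$, so $\Q f_j$ is $C$-Lipschitz on $B(0,1/\delta_j)$.

We have $f_j\geq\beta-C$, and $\beta$ is convex. If $P\in\Lambda$ and $\beta(P)=1$, convexity between $0$ and $P/\delta_j$ gives $\Q f_j(tP)\leq f(0)+t$ for $0\leq t\leq1/\delta_j$. Hence $\gamma=\beta$ on $\Lambda$, and the limit density is $\SQ(f\infc h_K)$ with
\[
  K=\{\sigma : a\cdot\sigma b\leq\beta(a\odot b)\text{ for all $a,b$}\}.
\]
For isotropic quadratic phases and $d\leq3$ this is the density found in~\cite{BIR21}. We see that microstructure in the sound phase does not alter the yield set.
\end{example}

\section{Concluding remarks}\label{sc:remarks}

Theorem~\ref{thm:main} reduces the computation of a $\Gamma$-limit to that of the cost $\gamma$ of a jump and of one symmetric-quasiconvex envelope. It does not evaluate these in general. If $f$ is convex, no envelope is needed, since $f\infc h_K$ is convex. Otherwise one meets the usual difficulties of quasiconvexity. In particular, we do not decide whether, for $d=2$, the envelope can always be computed by lamination.

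Two classes of mechanically important energies are not covered. Assumption (A2) excludes energies that blow up as $\det F\downarrow0$. It also excludes those whose relaxed growth remains quadratic in the volumetric strain, as in the classical Hencky model. In both cases the obstacle is the cut-off construction behind~\eqref{eq:cell}, and in the second case the surgery of Lemma~\ref{lem:replacement} would have to respect the divergence as well. Lemma~\ref{lem:cone} and the selection of good cubes are not affected. Whether~\eqref{eq:formula} holds for these classes is left open.

\end{document}
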